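\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{example}{Example}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Min}{Min}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\cP{\mathcal P}
\def\Mb{\overline M}
\def\wh{\widehat}

\title{Minimal volume and homology of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
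Let $M$ be a closed $n$-manifold that admits a metric of negative curvature. We prove that the volume of {\it any} metric on $M$ with $\Ric\geq-(n-1)$ bounds linearly the Betti numbers of $M$, the number of generators of $\pi_1M$ and, for $n\geq4$, the logarithm of the torsion in homology. The constant depends only on $n$. So the theorems of Gromov and of Bader--Gelander--Sauer hold with minimal volume in place of volume, with no pinching assumption. The bounds hold for all closed aspherical manifolds with hyperbolic fundamental group, and we give versions that allow cusps and flats. The proof adapts Avramidi's homological collapse of the thin part to metrics with no upper curvature bound.
\end{abstract}
\maketitle

\section*{Introduction}
Gromov \cite{BGS85,G82} proved that volume controls homology in negative curvature. If $(M,g_0)$ is a closed $n$-manifold with sectional curvature in $[-1,0)$, then over any field $\F$
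\begin{equation}\label{gromov}
\sum_kb_k(M;\F)\leq C_n\vol(M,g_0).
\end{equation}
The left side does not depend on the metric, and one would like the same to be true of the right side. The {\it minimal volume} $\MinVol(M)$ is the infimum of the volumes of all complete metrics on $M$ with sectional curvature in $[-1,1]$.

\begin{question}\label{mainq}
Is the total Betti number of a closed, negatively curved $n$-manifold at most $C_n\MinVol(M)$?
\end{question}

If the curvature of $g_0$ lies in $[-1,-a^2]$, then (\ref{gromov}) and the simplicial volume inequalities of \cite{G82} give such a bound with the constant $C_na^{-n}$. The recent version in \cite[Corollary 1.13]{Qian} also depends on the pinching. However, for $n\geq 4$ no single $a$ works for all negatively curved $n$-manifolds \cite{GT}.

The inequality (\ref{gromov}) has been extended to torsion when $n\neq3$ \cite{BGS20}, to orbifolds \cite{KS,Samet}, and to nonpositive curvature without flat planes \cite{Qian}. In each case the volume is that of the nonpositively curved metric. For general metrics on aspherical manifolds, Sauer bounded the $L^2$-Betti numbers \cite{Sauer09} and the growth of homology in residual towers \cite{Sauer16}. These invariants are computed in covers where the short loops have been unwrapped, and they do not control the homology of $M$ itself.

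We answer Question \ref{mainq} affirmatively. A lower Ricci bound suffices, and negative curvature enters only through the homotopy type. Write $\gen(\Gamma)$ for the least number of generators of a group $\Gamma$.

\begin{theorem}\label{main}
For each $n\geq2$ there is a constant $C_n$ with the following property. Let $M$ be a closed aspherical $n$-manifold with word hyperbolic fundamental group, and let $g$ be any Riemannian metric on $M$ with $\Ric\geq-(n-1)$. Then for every field $\F$
\begin{equation}\label{betti}
\gen(\pi_1M)+\sum_kb_k(M;\F)\leq C_n\vol(M,g).
\end{equation}
If $n\geq4$, then for every $k$ we also have
\begin{equation}\label{torsion}
\log|\tors H_k(M;\Z)|\leq C_n\vol(M,g).
\end{equation}
\end{theorem}

\begin{remark}
There are limits to how far this can be improved.
\begin{itemize}
\item Finite covers of an even dimensional hyperbolic manifold show that the linear rate in (\ref{betti}) is optimal.
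\item Hyperbolic Dehn fillings show that (\ref{torsion}) fails for $n=3$.
\item Some condition on the group is needed, since the product of any closed surface with a circle has minimal volume zero.
\end{itemize}
\end{remark}

Much less than hyperbolicity is needed for (\ref{betti}). Call a group {\it small} if it is nontrivial, finitely generated and virtually nilpotent. The {\it commensurator} $\Comm(N)$ of $N<\Gamma$ consists of those $\gamma$ for which $N\cap\gamma N\gamma^{-1}$ has finite index in both $N$ and $\gamma N\gamma^{-1}$. Our condition is
\begin{itemize}
\item[$(\star)$] $\Gamma$ is not virtually nilpotent, and the commensurator of every small subgroup is small.
\end{itemize}

\begin{theorem}\label{cusped}
Let $M$ be the interior of a compact aspherical $n$-manifold $\Mb$ whose fundamental group satisfies $(\star)$. Suppose the fundamental group of each boundary component, if there are any, has small image in $\pi_1M$. Then $(\ref{betti})$ holds for every complete metric $g$ on $M$ with $\Ric\geq-(n-1)$.
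\end{theorem}

\begin{example}
A non-elementary torsionfree group that is hyperbolic relative to small subgroups satisfies $(\star)$. Indeed, the commensurator of a small subgroup is then parabolic or cyclic \cite{Bowditch}. So the theorem applies to finite volume manifolds of pinched negative curvature, with a constant independent of the pinching.
\end{example}

When the commensurators are larger, we get bounds in a range of degrees. Below, $\rank$ is the Hirsch length, $\cd$ is cohomological dimension, and $\Min(\gamma)$ is the union of the axes of a covering translation $\gamma$.

\begin{theorem}\label{range}
Let $M$ be a closed aspherical $n$-manifold, and assume one of the following.
\begin{itemize}
\item[(a)] $\cd\Comm(N)+\rank N\leq d+1$ for every small subgroup $N<\pi_1M$.
\item[(b)] $M$ has a nonpositively curved metric for which $\dim\Min(\gamma)\leq d$ for all $\gamma\neq1$.
\end{itemize}
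Then for every metric $g$ on $M$ with $\Ric\geq-(n-1)$, the number $C_n\vol(M,g)$ is an upper bound for
\begin{itemize}
\item $b_k(M;\F)$, if $k>d$ or $k<n-d$,
\item $\log|\tors H_k(M;\Z)|$, if $k>d$ or $k<n-d-1$, and
\item $\gen(\pi_1M)$, if $d\leq n-2$.
\end{itemize}
\end{theorem}

\subsection*{Applications}
Taking the infimum over $g$ in Theorem \ref{main} gives a finiteness statement.

\begin{corollary}
Fix $n\geq4$ and $v>0$. Only finitely many graded groups occur as the integral homology of a closed, negatively curved $n$-manifold of minimal volume at most $v$.
\end{corollary}

The other two theorems apply to manifolds that contain flats.

\begin{corollary}
Let $M$ be a closed, nonpositively curved $n$-manifold. Suppose that $M$ is not flat and has isolated flats, or that each Jacobi operator $R(\cdot,v)v$ with $v\neq0$ has kernel of dimension less than $n/2$. Then $\sum_kb_k(M;\F)\leq C_n\MinVol(M)$.
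\end{corollary}
\begin{proof}
In the first case $\pi_1M$ is hyperbolic relative to virtually abelian subgroups \cite{HK}, so Theorem \ref{cusped} applies. In the second case, $\Min(\gamma)$ splits off the direction $v$ of the axes, so its tangent spaces lie in the kernel of $R(\cdot,v)v$. Thus Theorem \ref{range} applies with $d<n/2$, and this covers every degree.
\end{proof}

\subsection*{Methods}
The main idea comes from Avramidi's work on ends of nonpositively curved manifolds \cite{A}. He covers the thin part of the universal cover by patches and attaches a nilpotent group to each one. Patches are collected into {\it clumps} according to these groups, and ranks grow when clumps intersect. Each clump is enlarged to a set with no high dimensional homology. The enlarged sets are then glued into an {\it unfolding space}, which ignores the extra overlaps caused by enlarging. Cycles are filled there and mapped back.

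In our setting the thin part has no convexity, and a ball in it need not have bounded topology. So we enlarge each clump to a whole copy of the universal cover. Its quotient is a cover of $M$, and the local vanishing we need comes from group theory instead of from horospheres. The rest of $M$ is handled by Poincar\'e duality. Because of duality we do not need an efficient cell structure on $M$, but only an efficient fundamental cycle relative to the clumps.

\subsection*{An illustrative example}
Let $M$ be a hyperbolic Dehn filling of the figure eight knot complement. Crushing the core circle to a point gives the usual ideal triangulation with its vertex restored. So, up to homotopy, $M$ is a circle with two edges, four triangles and two tetrahedra attached. This bounds the Betti numbers independently of the slope. The triangles may wind around the circle many times, which is why the torsion in $H_1$ is unbounded. But a circle affects cohomology only in degrees $\leq2$. In dimension $n\geq4$, duality would move $H_1$ out of that range.

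\subsection*{The general argument}
For an arbitrary metric we find a similar space $W$. It is made by attaching at most $C_n\vol(M,g)$ cells to at most $C_n\vol(M,g)$ classifying spaces of small groups. It need not be homotopy equivalent to $M$, but it carries the fundamental class, and this is enough. There may be far more than $C_n\vol(M,g)$ clumps. Local vanishing lets us discard all those that the efficient cycle does not touch.

\subsection*{Relation to earlier work}
Mapping to a nerve and pushing into its $n$-skeleton is a technique of Gromov \cite{G82}, based on \cite{FF}. Bounding homology by the size of a fundamental cycle is also his idea, see \cite[Chapter 14]{Luck}. Both are used in \cite{Sauer09,Sauer16}. Delzant and Potyagailo \cite{DP} compared volume with complexity relative to elementary subgroups for hyperbolic $3$-manifolds. Cao, Cheeger and Rong \cite{CCR} used a degree argument with minsets to find local splittings of nonpositively curved manifolds that collapse. Case (b) of Theorem \ref{range} is a quantitative relative of their result.

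\subsection*{Contents}
Sections \ref{geometry} and \ref{topology} collect the geometric and topological tools. Section \ref{clumps} constructs the efficient cycle and the clumps. Section \ref{proofcusped} proves Theorem \ref{cusped}, and section \ref{overlap} proves Theorems \ref{range} and \ref{main}. We end with questions that the method leaves open.

\section{Ricci curvature and nilpotent groups}\label{geometry}
\subsection{Notation}
Throughout, $\Mb$ is a compact, connected, smooth, aspherical $n$-manifold with interior $M$, universal cover $X$ and fundamental group $\Gamma$. The group $\Gamma$ is torsionfree and $\cd\Gamma\leq n$. The boundary may be empty, and we assume that the fundamental group of each of its components has small image in $\Gamma$. We fix a complete metric $g$ on $M$ with $\Ric\geq-(n-1)$ and volume $V$, which we may assume is finite.

The orientation module is $\Z^w$, and $[M]\in H_n(\Mb,\partial\Mb;\Z^w)$ is the fundamental class. The letter $C$ denotes various constants depending only on $n$.

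\subsection{The Margulis lemma}
\begin{lemma}[\cite{KW}, see also {\cite[Section 11]{BGT}}]\label{margulis}
There is $\mu=\mu(n)\in(0,1)$ with the following property. Suppose a group acts properly discontinuously by isometries on a complete $n$-manifold with $\Ric\geq-(n-1)$. Then the elements that move a given point less than $\mu$ generate a virtually nilpotent group.
\end{lemma}

\subsection{Small groups}
A nontrivial subgroup of a small group is small. It has finite index exactly when the two ranks agree.

\begin{lemma}\label{small}
Let $N<\Gamma$ be small. Then $1\leq\rank N\leq n$, $\gen(N)\leq C$, and $\sum_kb_k(N;\F)\leq C$ for every field $\F$.
\end{lemma}
\begin{proof}
Since $N$ is torsionfree, it is the fundamental group of a closed infranilmanifold of dimension $\rank N=\cd N\leq n$. If $N_0$ is its maximal normal nilpotent subgroup, then $N/N_0$ is isomorphic to a finite subgroup of $GL_n(\Z)$ (see \cite{Dekimpe}). So $N/N_0$ has order at most $C$, by Minkowski's theorem. The group $N_0$ is an iterated extension of at most $n$ copies of $\Z$. Thus it has $n$ generators and total Betti number at most $2^n$. The spectral sequence of the extension now bounds $b_k(N;\F)$ for $k\leq n$.
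\end{proof}

\begin{lemma}\label{normalizer}
If $P<\Gamma$ is small and $H<P$ has infinite index, then $P\cap\Comm(H)$ has larger rank than $H$.
\end{lemma}
\begin{proof}
Let $P_0<P$ be nilpotent of finite index, with rational Malcev Lie algebra $\mathfrak p$. The group $H\cap P_0$ spans a proper subalgebra $\mathfrak h$. Since $\mathfrak p$ is nilpotent, the normalizer $\mathfrak n$ of $\mathfrak h$ is strictly larger than $\mathfrak h$. The group $P_0\cap\exp\mathfrak n$ has rank $\dim\mathfrak n$. It normalizes $P_0\cap\exp\mathfrak h$, which is commensurable with $H$.
\end{proof}

\section{Algebraic topology}\label{topology}
\subsection{Unfolding a $\Gamma$-complex}
By a $\Gamma$-complex we mean a CW complex $K$ with a cellular $\Gamma$-action in which the stabilizer of each cell fixes that cell pointwise. A cell is {\it free} if its stabilizer is trivial. The other cells form a subcomplex $K^s$. Put
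$$
\wh K=(X\times K)/\Gamma,
$$
and let $\pi:\wh K\to\Mb$ be the projection. Over a vertex with stabilizer $P$, the space $\wh K$ has a copy of the cover $X/P$. We use two standard consequences of the contractibility of $X$ (see \cite[Chapter VII]{Brown}).
\begin{itemize}
\item Let $L\supset K^s$ be an invariant subcomplex and $R$ a $\Gamma$-module. The homology and cohomology of $(\wh K,\wh L)$ with coefficients in $R$ are computed by $C_*(K,L)\otimes_\Gamma R$ and $\mathrm{Hom}_\Gamma(C_*(K,L),R)$. These have one copy of $R$ for each orbit of cells outside $L$.
\item The fundamental groups of the components of $\wh K$ are generated by one vertex stabilizer for each orbit of vertices, together with at most one element for each orbit of edges.\footnote{The part of $\wh K$ over the $1$-skeleton is a graph of spaces.}
\end{itemize}

\subsection{Local vanishing}
\begin{lemma}\label{vanish}
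Let $\Lambda<\Gamma$, and let $A$ be a union of boundary components of $X/\Lambda$.
\begin{itemize}
\item If $\Lambda$ has infinite index, then $H_n(X/\Lambda,A;\Z^w)=0$.
\item If some class in $H_n(X/\Lambda,A;\Z^w)$ projects to $[M]$, then $\Lambda=\Gamma$.
\end{itemize}
\end{lemma}
\begin{proof}
The boundary has dimension $n-1$, so the group in question injects into $H_n(X/\Lambda,\partial(X/\Lambda);\Z^w)\cong H^0_c(X/\Lambda;\Z)$. This is zero if the index is infinite. Otherwise it is generated by the fundamental class, which projects to $[\Gamma:\Lambda]\cdot[M]$.
\end{proof}

\subsection{Spaces that carry the fundamental class}
\begin{lemma}\label{carry}
Let $f:(W,A)\to(\Mb,\partial\Mb)$ be a map from a CW pair, and suppose $f_*z=[M]$ for some $z\in H_n(W,A;\Z^w)$. Then $f^*:H^*(\Mb;\F)\to H^*(W;\F)$ is injective. Moreover, $\gen(\Gamma)$ is at most the sum of $\gen(\pi_1W_i)$ over the components $W_i$ of $W$.
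\end{lemma}
\begin{proof}
We have $\alpha\cap[M]=f_*(f^*\alpha\cap z)$, so Poincar\'e--Lefschetz duality gives the first claim. For the second, choose a base path for each $W_i$, and let $\Lambda$ be generated by the images of the groups $\pi_1W_i$. Then $f$ lifts to $X/\Lambda$, so $\Lambda=\Gamma$ by Lemma \ref{vanish}.
\end{proof}

\subsection{Torsion}
The next estimate is due to Gabber, see \cite{Soule}.
\begin{lemma}\label{gabber}
Consider a cochain complex of based free abelian groups of rank at most $m$. Suppose that each row of each differential has $\ell^1$-norm at most $n+1$. Then the torsion in each cohomology group has order at most $(n+1)^m$.
\end{lemma}
\begin{proof}
The torsion in cohomology embeds in the torsion of the cokernel of a differential. The order of the latter divides each nonzero minor of maximal size. By Hadamard's inequality such a minor has absolute value at most $(n+1)^m$.
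\end{proof}

\section{Patches and clumps}\label{clumps}
\subsection{Patches}
Put $\varepsilon=\mu/4$. Choose disjoint open collars $E_j$ of the components of $\partial\Mb$, and let $M_0$ be their complement.\footnote{If $M$ is closed, there are no collars and $M_0=M$.} Since $g$ is complete, the closed $\varepsilon$-neighborhood $M_1$ of $M_0$ is compact. Let $\{p_i\}$ be a maximal $\varepsilon$-separated subset of $M_1$. The balls $B(p_i,2\varepsilon)$ and the collars $E_j$ form a finite open cover of $\Mb$. By the Bishop--Gromov inequality, its multiplicity is at most $C$.

A {\it patch} is a component of the preimage in $X$ of one of these sets. Let $K$ be the nerve of the cover of $X$ by patches. It has the following properties.
\begin{itemize}
\item $\dim K\leq C$.
\item $K$ is a $\Gamma$-complex. Indeed, distinct vertices of a simplex lie over distinct members of the cover of $\Mb$, so they cannot be permuted.
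\item The stabilizer $\Gamma_\sigma$ of each simplex $\sigma$ is trivial or small.
\end{itemize}
It suffices to check the last point for vertices. The stabilizer of a patch over $B(p_i,2\varepsilon)$ is generated by the finitely many elements that move a lift of $p_i$ less than $4\varepsilon$, so Lemma \ref{margulis} applies. The stabilizer of a patch over $E_j$ is small by assumption.

\subsection{The map to the nerve}
To the ball $B(p_i,2\varepsilon)$ and the collar $E_j$ we assign the functions
$$
\max\{0,\tfrac32\varepsilon-d(x,p_i)\}\quad\text{and}\quad\max\{0,d(x,M\setminus E_j)-\tfrac12\varepsilon\}
$$
on $M$. They are $1$-Lipschitz, and their closed supports lie in the corresponding open sets. Their sum is at least $\varepsilon/2$, by the choice of the $p_i$ on $M_1$ and by the definition of $M_1$ elsewhere. Dividing by the sum gives a $C$-Lipschitz partition of unity. It is locally constant outside a compact subset of $M$, so it extends to $\Mb$.

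Lifting it to the patches defines an equivariant map $\phi:X\to K$. Every point has a neighborhood that $\phi$ sends into a single closed simplex, and every component of $\partial X$ is sent to a vertex of $K^s$. Give each simplex the standard Euclidean metric. The $n$-dimensional Jacobian $J\phi$ descends to $M$, and
\begin{equation}\label{area}
\int_MJ\phi\leq CV.
\end{equation}

\subsection{An efficient cycle}
The map $x\mapsto(x,\phi(x))$ descends to a section
$$
s:(\Mb,\partial\Mb)\to(\wh K,\wh{K^s})
$$
of $\pi$. We have no bound in terms of $V$ on the number of orbits of simplices in $K$. However, few of them are needed to represent $s_*[M]$.

\begin{proposition}\label{cycle}
There is an invariant subcomplex $Q\subset K$ of dimension at most $n$, with at most $CV$ orbits of simplices, and a class $c\in H_n(\wh Q,\wh{Q^s};\Z^w)$ whose image in $H_n(\wh K,\wh{K^s};\Z^w)$ is $s_*[M]$.
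\end{proposition}
\begin{proof}
We first push $\phi$ into the $n$-skeleton. Supp{o}se its image lies in the $m$-skeleton, where $m>n$. Since $\Mb$ is compact, the image meets finitely many orbits of open $m$-simplices. It meets each such simplex $\sigma$ in a relatively closed set of measure zero.

For $q$ in the concentric simplex of half the size, let $\rho_q:\sigma\setminus\{q\}\to\partial\sigma$ be radial projection. Near a point $y$ it expands $n$-dimensional volume by a factor of at most $C|y-q|^{-n}$. Since $m>n$, the average of this factor over $q$ is at most $C$, uniformly in $y$. By Fubini's theorem, we can choose $q$ outside the image so that composing with $\rho_q$ multiplies the contribution of the orbit of $\sigma$ to (\ref{area}) by at most $C$.

Make one such choice for each orbit and extend it equivariantly. This is possible because $\Gamma_\sigma$ fixes $\sigma$ pointwise. The new map is locally Lipschitz and lands in the $(m-1)$-skeleton. It is equivariantly homotopic to the old one, relative to a neighborhood of $\partial X$. After at most $\dim K\leq C$ steps, $\phi$ lands in the $n$-skeleton and still satisfies (\ref{area}), with a larger $C$. The class $s_*[M]$ has not changed.

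Orient $X$. For an oriented free $n$-simplex $\sigma$, the preimage in $X$ of its interior projects injectively to a relatively compact subset of $M$. Let $a_\sigma\in\Z$ be the degree of $\phi$ over $\sigma$. In the complex $C_*(K,K^s)\otimes_\Gamma\Z^w$, the class $s_*[M]$ is represented by the cycle $\sum a_\sigma\sigma$, summed over orbit representatives. The degree formula gives
$$
\vol(\Delta^n)\sum|a_\sigma|\leq\int_MJ\phi\leq CV.
$$
Let $Q$ be the union of the closed free $n$-simplices with $a_\sigma\neq0$. The $a_\sigma$ are integers, so $Q$ has at most $CV$ orbits of simplices. The cycle lies in the subcomplex $C_*(Q,Q^s)\otimes_\Gamma\Z^w$, where it defines $c$.
\end{proof}

\subsection{Maximal small groups}
We say $N$ is {\it virtually contained} in $N'$ if $N\cap N'$ has finite index in $N$. Let $\cP$ be the set of small subgroups of $\Gamma$ that equal their own commensurator and are not virtually contained in a small group of larger rank. The group $\Gamma$ acts on $\cP$ by conjugation, and the stabilizer of $P$ is $P$.

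\begin{lemma}\label{unique}
If $(\star)$ holds, then every small subgroup of $\Gamma$ is contained in exactly one member of $\cP$.
\end{lemma}
\begin{proof}
Let $N$ be small. Choose a small group $N'$ of the largest possible rank that virtually contains $N$. Its commensurator is small and contains it, so the two have the same rank and are commensurable. Hence $\Comm(N')\in\cP$. So every small group is virtually contained in a member of $\cP$.

Next we show that distinct members meet trivially. If not, choose $P_1\neq P_2$ so that $H=P_1\cap P_2$ is nontrivial and has the largest possible rank. If $H$ had finite index in one of the $P_i$, then the two would have equal rank. They would then be commensurable, and so equal. Thus $H$ has infinite index in both.

By $(\star)$ and the first paragraph, $\Comm(H)$ is virtually contained in some $P_3\in\cP$. For $i=1,2$, Lemma \ref{normalizer} gives
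$$
\rank(P_3\cap P_i)\geq\rank(\Comm(H)\cap P_i)>\rank H.
$$
The choice of $H$ now forces $P_1=P_3=P_2$, a contradiction.

It follows that $N$ is virtually contained in exactly one $P\in\cP$. By uniqueness $N$ normalizes $P$, so $N<\Comm(P)=P$.
\end{proof}

\subsection{Clumps}\label{label}
Assume $(\star)$. Label each simplex $\sigma$ of $K^s$ by the member of $\cP$ that contains $\Gamma_\sigma$. The stabilizer of a face of $\sigma$ contains $\Gamma_\sigma$, so the face gets the same label. Thus the labels define a locally constant equivariant map
$$
\lambda:K^s\to\cP.
$$
Its fibers are the {\it clumps}. We will replace the clump labeled $P$ by the cover $X/P$. So the unfolding space is $\wh\cP=\coprod X/P$, with one component for each conjugacy class in $\cP$. These components are disjoint, although each of them projects onto $\Mb$.

\section{Proof of Theorem \ref{cusped}}\label{proofcusped}
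\subsection{Collapsing the clumps}
Form the $\Gamma$-complex $K'$ from $K\sqcup\cP$ by identifying each $x\in K^s$ with $\lambda(x)$. Its cells are the points of $\cP$ and the free simplices of $K$. Let $Q'\subset K'$ be the image of $Q$, and put
$$
W=\wh{Q'},\qquad L=Q'\cup\cP.
$$
The map $s$ induces a section $s':\Mb\to\wh{K'}$. It sends $\partial\Mb$ homeomorphically onto a union $A$ of boundary components of $\wh\cP$.

\subsection{Discarding unused clumps}
We claim that
\begin{itemize}
\item some class $z\in H_n(W,A\cap W;\Z^w)$ projects to $[M]$.
\end{itemize}
All coefficients in this subsection are $\Z^w$. By Proposition \ref{cycle}, the image of $s'_*[M]$ in $H_n(\wh{K'},\wh\cP)$ comes from $H_n(\wh L,\wh\cP)$. So its image in $H_n(\wh{K'},\wh L)$ is zero. The exact sequence
$$
H_n(\wh L,A)\to H_n(\wh{K'},A)\to H_n(\wh{K'},\wh L)
$$
shows that $s'_*[M]$ comes from a class $z\in H_n(\wh L,A)$. Since $s'$ is a section, $z$ projects to $[M]$.

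The space $\wh L$ is the disjoint union of $W$ and the covers $X/P$ for the conjugacy classes not met by $\lambda(Q^s)$. Each such $P$ has infinite index, because $\Gamma$ is not virtually nilpotent. By Lemma \ref{vanish}, these covers contribute nothing to $H_n(\wh L,A)$. This proves the claim.

\subsection{Counting}
The complex $Q'$ has at most $CV$ orbits of free cells and at most $CV$ orbits of vertices in $\cP$. The long exact sequence of the pair $(W,W\cap\wh\cP)$ and Lemma \ref{small} give
$$
\sum_kb_k(W;\F)\leq CV.
$$
Similarly, Lemma \ref{small} shows that the fundamental groups of the components of $W$ need at most $CV$ generators in total. Lemma \ref{carry} transfers both bounds to $M$. This proves Theorem \ref{cusped}.\qed

\section{Overlapping clumps (Proof of Theorems \ref{range} and \ref{main})}\label{overlap}
From now on $M$ is closed, and we no longer assume $(\star)$. The bounds will follow from a collapse of the whole thin part.

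\begin{proposition}\label{collapse}
Under either hypothesis of Theorem \ref{range}, the projection $\wh{K^s}\to M$ factors up to homotopy through a map $Y\to M$ from a CW complex with
\begin{equation}\label{ydim}
H_j(Y;R)=H^j(Y;R)=0
\end{equation}
for all $j>d$ and all $\Gamma$-modules $R$.
\end{proposition}

\subsection{Assembly by growing ranks}
We prove the proposition in case (a). Order the commensurability classes of small subgroups by virtual containment, and let $\mathcal B$ be the order complex. The assignment $\sigma\mapsto[\Gamma_\sigma]$ reverses order. So it defines an equivariant simplicial map from the barycentric subdivision of $K^s$ to $\mathcal B$. Thus the projection factors through $Y=\wh{\mathcal B}$.

A $p$-simplex $\tau$ of $\mathcal B$ is a strictly increasing chain $[N_0]<\dots<[N_p]$. The ranks increase strictly, so $\rank N_p\geq p+1$. The stabilizer $\Gamma_\tau$ lies in $\Comm(N_p)$, and therefore
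$$
\cd\Gamma_\tau\leq d+1-\rank N_p\leq d-p.
$$
Consider the spectral sequence
$$
E^1_{p,q}=\bigoplus_{\tau}H_q(\Gamma_\tau;R)\Longrightarrow H_{p+q}(Y;R),
$$
where $\tau$ runs over orbit representatives of $p$-simplices. All terms with $p+q>d$ vanish. The same holds in cohomology, with products in place of sums. This proves (\ref{ydim}).

\subsection{Assembly in minsets}
Now consider case (b). In this subsection $X$ carries the nonpositively curved metric, not $g$. We use the flat torus and solvable subgroup theorems \cite[II.7]{BH}. They say that small subgroups of $\Gamma$ are virtually abelian, and that $\Min(A)=\bigcap_{a\in A}\Min(a)$ is nonempty and convex for each finitely generated abelian $A<\Gamma$.

For a simplex $\sigma$ of $K^s$, let $X_\sigma$ be the union of the sets $\Min(A)$ over the finite index abelian subgroups $A<\Gamma_\sigma$.
\begin{itemize}
\item The union is directed, so $X_\sigma$ is convex and hence contractible.
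\item $X_{\gamma\sigma}=\gamma X_\sigma$. In particular, $X_\sigma$ is $\Gamma_\sigma$-invariant.
\item If $\tau$ is a face of $\sigma$, then $\Gamma_\sigma<\Gamma_\tau$, and so $X_\tau\subset X_\sigma$.
\end{itemize}
By induction over the skeleta, we build an equivariant map $X\times K^s\to X$ that sends each $X\times\sigma$ into $X_\sigma$. The extension from $X\times\partial\sigma$ to $X\times\sigma$ exists because $\Gamma_\sigma$ acts freely there and $X_\sigma$ is contractible. Geodesics give an equivariant homotopy from this map to the projection.

So $\wh{K^s}\to M$ is homotopic to a map into the image $Z\subset M$ of $\bigcup_{\gamma\neq1}\Min(\gamma)$. The set $Z$ is a countable union of compact sets of dimension at most $d$. By the sum theorem of dimension theory, it has covering dimension at most $d$. Take a locally finite open cover of $Z$ of multiplicity at most $d+1$, with mesh much smaller than the injectivity radius, and let $Y$ be its nerve.

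Send each vertex of $Y$ to a point of the corresponding set, and extend to a map $Y\to M$ by geodesic coning. A partition of unity gives a map $Z\to Y$. The composite is close to the inclusion of $Z$, and hence homotopic to it. Since $\dim Y\leq d$, this finishes the proof of Proposition \ref{collapse}.\qed

\subsection{Homology}
Let $M_Y\simeq M$ be the mapping cylinder of $Y\to M$. By homotopy extension, $\pi$ is homotopic to a map of pairs
$$
f:(\wh K,\wh{K^s})\to(M_Y,Y).
$$
Since $\pi s$ is the identity, Proposition \ref{cycle} shows that $f_*c$ is the image of $[M]$ in $H_n(M_Y,Y;\Z^w)$. From now on we restrict $f$ to $(\wh Q,\wh{Q^s})$.

Suppose $\alpha\in H^k(M_Y,Y;R)$ has image $\bar\alpha\in H^k(M;R)$. By naturality of the relative cap product,
$$
\bar\alpha\cap[M]=\alpha\cap f_*c=f_*(f^*\alpha\cap c)\quad\text{in }H_{n-k}(M;R\otimes\Z^w).
$$
So, by Poincar\'e duality, $f^*\alpha=0$ implies $\bar\alpha=0$. By (\ref{ydim}), the map $\alpha\mapsto\bar\alpha$ is onto for $k>d$ and bijective for $k>d+1$. We conclude that
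\begin{itemize}
\item $H^k(M;R)$ is a subquotient of $H^k(\wh Q,\wh{Q^s};R)$ for $k>d$, and
\item $H^k(M;R)$ is isomorphic to a subgroup of $H^k(\wh Q,\wh{Q^s};R)$ for $k>d+1$.
\end{itemize}

Take $R=\F$ or $\F\otimes\Z^w$. Since $Q$ has at most $CV$ orbits of simplices, the first point gives $\dim H^k(M;R)\leq CV$ for $k>d$. This bounds $b_k(M;\F)$ for $k>d$. By duality it also bounds it for $k<n-d$.

Now take $R=\Z$ or $\Z^w$. A simplex of $Q$ has at most $n+1$ facets, so Lemma \ref{gabber} applies to the cochain complex of $(\wh Q,\wh{Q^s})$. The second point gives $\log|\tors H^k(M;R)|\leq CV$ for $k>d+1$. Finally,
$$
\tors H_k(M;\Z)\cong\tors H^{k+1}(M;\Z),\qquad H_k(M;\Z)\cong H^{n-k}(M;\Z^w).
$$
These give the torsion bound for $k>d$ and for $k<n-d-1$, respectively.

\subsection{Generators}
Assume $d\leq n-2$. By Lemma \ref{small}, the fundamental groups of the components of $\wh Q$ need at most $CV$ generators in total. Choose base paths, and let $\Lambda<\Gamma$ be generated by the images of these generators. Then $f$ lifts to a map $(\wh Q,\wh{Q^s})\to(M',Y')$, where $M'$ is the cover of $M_Y$ corresponding to $\Lambda$ and $Y'$ is the preimage of $Y$.

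Apply (\ref{ydim}) with $R=\Z^w$ and with $R=\Z[\Gamma/\Lambda]\otimes\Z^w$. It shows that $Y$ and $Y'$ have no $\Z^w$-homology in degrees $n-1$ and $n$. So the horizontal maps in
$$
\begin{array}{ccc}
H_n(M';\Z^w)&\to&H_n(M',Y';\Z^w)\\
\downarrow&&\downarrow\\
H_n(M_Y;\Z^w)&\to&H_n(M_Y,Y;\Z^w)
\end{array}
$$
are isomorphisms. The class $f_*c$ lifts to the upper right corner, so $[M]$ lifts to the upper left corner. Lemma \ref{vanish} gives $\Lambda=\Gamma$. This completes the proof of Theorem \ref{range}.\qed

\begin{proof}[Proof of Theorem \ref{main}]
In a torsionfree hyperbolic group, small subgroups and their commensurators are infinite cyclic \cite[III.$\Gamma$.3]{BH}. The group $\Gamma$ itself is not cyclic, since $\cd\Gamma=n\geq2$. So $(\star)$ holds, and (\ref{betti}) follows from Theorem \ref{cusped}.

Hypothesis (a) of Theorem \ref{range} holds with $d=1$. It gives (\ref{torsion}) for $k\geq2$ and for $k\leq n-3$. When $n\geq4$, these two ranges cover every $k$.
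\end{proof}

\section{Questions}
\subsection{Large minsets}
Gromov also proved (\ref{gromov}) for real analytic manifolds of curvature in $[-1,0]$ with no Euclidean factor \cite{BGS85}. Their minsets can have dimension $n/2$ or more, and then Theorem \ref{range} misses the middle degrees.

\begin{question}
Does $\sum_kb_k(M;\F)\leq C_n\MinVol(M)$ hold for all closed, real analytic, nonpositively curved manifolds with no Euclidean factor?
\end{question}

\subsection{Finiteness}
The space $W$ carries the fundamental class of $M$, but it does not give a presentation of $\pi_1M$. So our argument bounds the number of homology types, and not the number of homotopy types.

\begin{question}
For $n\geq4$, do the closed, negatively curved $n$-manifolds of minimal volume at most $v$ fall into finitely many homotopy types?
\end{question}

\subsection{Simplicial volume}
The count in Proposition \ref{cycle} depends on the coefficients of the cycle being integers. It says nothing about real cycles of small norm.

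\begin{question}
Does Theorem \ref{main} hold with simplicial volume in place of $\vol(M,g)$?
\end{question}

\end{document}
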